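# Small doubling in connected groups comes from Lie quotients of small dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a compact set of measure doubling at most $K$ in a connected unimodular locally compact group. We show that $A$ has density at least $K^{-O(1)}$ in the preimage of a subset of a Lie quotient of dimension $O(\log^2K)$. If the density may be any positive function of $K$, the dimension can be lowered to the optimal value $\lfloor\log K\rfloor(\lfloor\log K\rfloor+1)/2$. An, Jing, Tran and Zhang proved this dimension bound for noncompact groups only, and with no density bound.

## 1. Introduction

Throughout, $G$ is a connected unimodular locally compact group with Haar measure $\mu$. We write $\log=\log_2$ and $q(n)=n(n+1)/2$. A set $A$ has *doubling at most $K$* if it is compact and $0<\mu(A)$, $\mu(A^2)\le K\mu(A)$. *Simple* means connected with simple Lie algebra.

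### Previous results

The main theorem of An, Jing, Tran and Zhang [AJTZ] is the following. If $G$ is noncompact and $\mu(A^2)<K\mu(A)$, then there is a compact normal subgroup $H$ such that $G/H$ is a Lie group of dimension at most $q(\lfloor\log K\rfloor)$. Moreover, the image of $A$ in $G/H$ has doubling at most $64K^6$.

The dimension bound is sharp. It rests on the Brunn–Minkowski inequality of [JTZ], whose sharp form was completed by Jing and Tran [JT]. Kong, Peng and Tran [KPT] improved $64K^6$ to $K^3$, for every quotient, and conjectured $K^2$.

These results do not show that $A$ comes from the quotient, because $A$ may be an arbitrarily small part of $AH$. For $A=[0,1]\times[0,\varepsilon]\subset\mathbb R\times\mathbb T$, the construction of [AJTZ] gives $H=\mathbb T$ and $\mu(AH)/\mu(A)=1/\varepsilon$. Carolino's structure theorem [Ca] controls $\dim G/H$ and $\mu(AH)/\mu(A)$ together, but only by unspecified functions of $K$.

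For a fixed compact Lie group, Machado [M1] found the least doubling of sets whose measure tends to $0$. Ellis, Kindler, Lifshitz and Minzer [EKLM] proved growth estimates, uniform in the rank, for sets of large measure.

### New results

In both theorems $G$ may be compact or noncompact.

**Theorem A (sharp dimension).** *For every $K\ge1$ there is $C(K)$, independent of $G$, with the following property. If $A\subset G$ has doubling at most $K$, then there is a compact normal subgroup $H$ such that $G/H$ is a Lie group and*
$$\dim G/H\le q(\lfloor\log K\rfloor),\qquad \mu(AH)\le C(K)\,\mu(A).$$

**Theorem B (polynomial bounds).** *There is an absolute constant $C$ with the following property. If $A\subset G$ has doubling at most $K$, then there is a compact normal subgroup $H$ such that $G/H$ is a Lie group and*
$$\dim G/H\le C(\log K)^2,\qquad \mu(AH)\le K^{C}\mu(A).$$

In both cases the image of $A$ has doubling at most $K^3$, by [KPT]. Theorem B is a statement of polynomial Freiman–Ruzsa type. It gives a growth estimate that is uniform in both the group and the measure.

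**Corollary C.** *There is an absolute $c>0$ such that every compact subset $A$ of a compact simple Lie group of rank $r$ satisfies, for normalized Haar measure,*
$$\mu(A^2)\ge\min\{2^{cr}\mu(A),\ \mu(A)^{1-c}\}.$$

Indeed, apply Theorem B with $K=\mu(A^2)/\mu(A)$. Either $H=G$ and $1\le K^C\mu(A)$, or $H$ is finite and $r^2\le\dim G\le C(\log K)^2$.

Section 7 shows that Theorem B is optimal up to the value of $C$, and that the two theorems cannot be merged. It also shows that the exponent in $K^3$ is optimal, which **disproves the conjecture of [KPT]**. The constant $C(K)$ comes from a compactness argument, and we do not estimate it.

## 2. Preliminaries

For a compact subgroup $H$, we write $\mu_H(E)$ for the normalized Haar measure of $E\cap H$. Quotients by compact normal subgroups carry the image measure.

An *$M$-approximate group* is a compact symmetric neighbourhood $\Lambda$ of $1$ such that $\Lambda^2$ is covered by at most $M$ left translates of $\Lambda$. We always take $M\ge2$. If $H$ is a closed subgroup, each set $x\Lambda\cap H$ lies in a left translate of $\Lambda^2\cap H$. Hence $\Lambda^j\cap H$ is covered by $M^{j-1}$ such translates, and $\Lambda^2\cap H$ is an $M^3$-approximate group in $H$.

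### Quoted results

Besides standard Lie theory and harmonic analysis, we use the following.

**(F1)** (Gleason–Yamabe.) Every neighbourhood of $1$ in $G$ contains a compact normal subgroup with Lie quotient.

**(F2)** (Kemperman [Ke].) For nonempty compact $X,Y\subset G$, we have $\mu(XY)\ge\min\{\mu(X)+\mu(Y),\mu(G)\}$.

**(F3)** (Tao [T, Theorem 4.6].) If $A$ has doubling at most $K$, there are $M=(2K)^{O(1)}$ and an $M$-approximate group $\Lambda$ with $\mu(\Lambda)\le M\mu(A)$, such that $A$ is covered by $M$ left translates and by $M$ right translates of $\Lambda$. (Tao uses open sets. Enlarge $A$ slightly, and take the closure of the square of his approximate group.)

**(F4)** (Gowers–Green–Manners–Tao [GGMT, Theorem 1.3], combined with Balog–Szemerédi–Gowers.) Let $E\subset\mathbb Z^d$ be finite with $\|1_E*1_E\|_2^2\ge|E|^3/M$. Then some $E'\subset E$ with $|E'|\ge M^{-O(1)}|E|$ has affine dimension $O(\log M)$.

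**(F5)** (Lichnerowicz; Bakry–Émery [BE].) Give a compact simple Lie group the metric defined by minus the Killing form, so that its Ricci curvature is $1/4$. Then the nonzero eigenvalues of $-\Delta$ are at least $1/4$, and $\|e^{4\Delta}\|_{L^2\to L^8}\le1$.

**(F6)** (Machado [M1, Theorems 1.4 and 1.5]; used only for Theorem A.) Fix a compact simple Lie group $S$ of dimension $d$, with a bi-invariant metric.

1. For every $\delta>0$, each $M$-approximate group of sufficiently small measure is covered by $C(d,M)$ translates of the $\delta$-neighbourhood of a proper closed connected subgroup.
2. Nonempty compact subsets $X,Y$ of the $\varepsilon$-ball about $1$ satisfy $\mu(XY)^{1/d}\ge(1-O_S(\varepsilon^2))(\mu(X)^{1/d}+\mu(Y)^{1/d})$.

When $G$ is a Lie group, $N$ denotes its largest compact connected normal subgroup. We have $N=TS_1\cdots S_p$, where $T$ is a torus central in $G$ and the $S_i$ are commuting compact simple normal subgroups of $G$. Every compact normal subgroup of $G/N$ is finite. So the theorem of [AJTZ] gives:

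**(F7)** If $m$ is an integer and $G/N$ contains a set of doubling less than $2^{m+1}$, then $m\ge0$ and $\dim G/N\le q(m)$.

### Fibres

Let $H$ be a compact normal subgroup, and let $A$ have doubling at most $K$. Put
$$f_A(xH)=\mu_H(x^{-1}A),\qquad \delta_H(A)=\sup f_A,\qquad E_t=\{f_A\ge t\}\subset G/H\quad(t>0).$$
The function $f_A$ is upper semicontinuous. So $E_t$ is a compact subset of the image of $A$, and $\mu(A)=\int_0^1\mu(E_t)\,dt$. The next two lemmas are versions of the spillover argument of [JTZ, KPT].

**Lemma 1.** *With $\Lambda$ as in (F3) and $j\ge1$,*
$$M^{-j-2}\mu_H(\Lambda^j)\le\frac{\mu(A)}{\mu(AH)}\le\delta_H(A)\le K\frac{\mu(A)}{\mu(AH)}.$$

*Proof.* Each fibre of $\Lambda^{j+1}$ over $\Lambda H$ has measure at least $\mu_H(\Lambda^j)$. Thus $\mu(\Lambda H)\mu_H(\Lambda^j)\le M^{j+1}\mu(A)$. Together with $\mu(AH)\le M\mu(\Lambda H)$, this gives the first inequality. The second is immediate. For the third, $f_{A^2}\ge f_A(xH)$ on $AxH$, and $\mu(AxH)=\mu(AH)$. ∎

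**Lemma 2.**

(a) *Let $\kappa>0$. Suppose that $\mu_H(XY)\ge\kappa\min\{\mu_H(X),\mu_H(Y)\}$ for all sets $X=x^{-1}A\cap H$ and $Y=Ay^{-1}\cap H$. Then some $E_t$ has doubling at most $K/\kappa$. One may always take $\kappa=1$.*

(b) *If $\delta_H(A)\ge\delta>0$ and $K'>K$, then $E_t$ has doubling at most $K'$ for some $t\ge t_0:=\delta(1/K-1/K')$.*

*Proof.* Conjugation preserves $\mu_H$, so $\mu_H(Y)=f_A(yH)$ and $\mu_H(XY)\le f_{A^2}(xyH)$. Therefore $f_{A^2}\ge\kappa t$ on $E_t^2$, and
$$\kappa\int_0^1\mu(E_t^2)\,dt\le\mu(A^2)\le K\int_0^1\mu(E_t)\,dt.$$
This proves (a).

For (b), Lemma 1 gives $\mu(E_t)\le K\mu(A)/\delta$. Hence $\int_{t_0}^1\mu(E_t)\,dt\ge(K/K')\mu(A)$. On the other hand, $\int_{t_0}^1\mu(E_t^2)\,dt\le K\mu(A)$. ∎

## 3. Tori

**Proposition 3.** *Let $B$ be an $M$-approximate group in a torus $T$. There is a closed subgroup $H$ with $\dim T/H=O(\log M)$ and $\mu_H(B^2)\ge M^{-O(1)}$.*

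*Proof.* We apply (F4) in the dual group. Put $Q=1/\mu(B)$, $g=Q^2\,1_B*1_B$ and $u=\hat g$. Then $0\le g\le Q1_{B^2}$ and $\int g=1$. Also $0\le u\le1$ and $\sum u=Q$. By Parseval and Hölder,
$$\|u*u\|_2^2=\int g^4\ge\mu(B^2)^{-3}\ge(Q/M)^3.$$

Let $\eta=1/(16M^3)$, $E=\{u\ge\eta\}$ and $u'=u1_{E^c}$. We have $u*u\le1_E*1_E+2u'*u$ and
$$\|u'*u\|_2\le\|u'\|_2\|u\|_1\le\eta^{1/2}Q^{3/2}.$$
Consequently
$$|E|^3\ge\|1_E*1_E\|_2^2\ge\frac{Q^3}{4M^3},\qquad |E|\le Q/\eta.$$

By (F4), some coset $\xi+V$ of a subgroup $V\le\hat T$ of rank $O(\log M)$ contains at least $M^{-O(1)}Q$ elements of $E$. Let $H$ be the annihilator of $V$. Then $\dim T/H=\operatorname{rank}V$, and
$$M^{-O(1)}Q\le\sum_{\xi+V}u=\int_H g\,\bar\xi\,d\mu_H\le Q\,\mu_H(B^2).\qquad∎$$

## 4. Compact semisimple groups

We will see that an approximate group contains a polynomial proportion of the $4$-torsion of every maximal torus. To use this, we first show that convolution with random $4$-torsion elements is strongly smoothing.

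In Lemmas 4–6, $S$ is a simply connected compact simple group of rank $r$. It has maximal torus $T$, Weyl group $W$, and half-sum of positive roots $\rho$. Write $T[j]=\{t\in T:t^j=1\}$. Let $V_\lambda$ be the irreducible representation of highest weight $\lambda$, with character $\chi_\lambda$. The corresponding eigenvalue of $-\Delta$ is
$$\omega_\lambda=\frac{(\lambda,\lambda+2\rho)}{(\theta,\theta+2\rho)},$$
where $\theta$ is the highest root.

**Lemma 4.** *If $t\in T$ and $t^\alpha=\pm1$ for every root $\alpha$, then*
$$\frac{|\chi_\lambda(t)|}{\dim V_\lambda}\le\max_{s\in Wt}\ \prod_{\alpha>0,\ s^\alpha=-1}\frac{(\rho,\alpha)}{(\lambda+\rho,\alpha)}.$$

*Proof.* For regular $x$, Weyl's formula reads $\chi_\lambda(x)=\sum_{w\in W}F(wx)$, where $F(x)=x^\lambda\prod_{\alpha>0}(1-x^{-\alpha})^{-1}$.

For $s\in Wt$, the roots with $s^\alpha=1$ form a root system $\Phi_s$. Its Weyl group $W_s$ fixes $s$. Let $\rho_s$ be the half-sum of $\Phi_s^+$. For small regular $Z$,
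$$F(s\exp Z)=\frac{s^\lambda e^{i(\lambda+\rho)(Z)}}{\prod_{\alpha\in\Phi_s^+}2i\sin\frac{\alpha(Z)}2\ \prod_{\alpha>0,\ s^\alpha=-1}2\cos\frac{\alpha(Z)}2}.$$
Under $W_s$, the first product is alternating and the second is invariant.

Put $x=t\exp(\varepsilon Z)$, and split $W$ into the cosets $wW_t=W_sw$, where $s=wt$. Let $\varepsilon\to0$. As in the proof of Weyl's dimension formula, the contribution of one coset tends to
$$2^{-\#\{\alpha>0:\,s^\alpha=-1\}}\ s^\lambda\prod_{\alpha\in\Phi_s^+}\frac{(\lambda+\rho,\alpha)}{(\rho_s,\alpha)}.$$
Dividing by $\dim V_\lambda=\prod_{\alpha>0}(\lambda+\rho,\alpha)/(\rho,\alpha)$ gives
$$\frac{\chi_\lambda(t)}{\dim V_\lambda}=\sum_{wW_t}c_w\,s^\lambda\prod_{\alpha>0,\ s^\alpha=-1}\frac{(\rho,\alpha)}{(\lambda+\rho,\alpha)},$$
where the $c_w$ are positive and independent of $\lambda$. Taking $\lambda=0$ shows that $\sum c_w=1$. ∎

**Lemma 5.** *There is an absolute $c>0$ such that, for all $\lambda\ne0$,*
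$$\phi_\lambda:=\frac{\dim V_\lambda^{T[4]}}{\dim V_\lambda}\le e^{-c\min(\omega_\lambda,r)}.$$

*Proof.* First fix $S$. The group $T[4]$ is not central, so its conjugates generate $S$. Since $S$ has a finitely generated dense subgroup, finitely many of these conjugates, say $j$, generate a dense subgroup. Their fixed spaces in $V_\lambda$ intersect in $0$, so $\phi_\lambda\le1-1/j$. This handles any finite list of groups. We may therefore assume that $S$ is classical of large rank.

Use the standard coordinates $e_1,\dots,e_m$, with $m=r+1$ in type A and $m=r$ otherwise. Then
$$|\rho_i|\le m,\qquad(\rho,\alpha)\le2m,\qquad(\theta,\theta+2\rho)\ge m.$$

The number $\phi_\lambda$ is at most the average of $\chi_\lambda/\dim V_\lambda$ over $T[2]$. Consider the homomorphism $T[2]\to\{\pm1\}^m$ given by $t\mapsto(t^{e_i})_i$. Its image contains every vector with an even number of minus signs, as one sees from the coroots of the roots $e_i-e_j$.

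Call $t$ *balanced* if each sign occurs at least $m/3$ times. This property is $W$-invariant. By Hoeffding's inequality, it fails for a proportion at most $4e^{-m/18}$ of $T[2]$.

Let $s$ be balanced, with sign classes $I$ and $I'$. Put
$$\psi(x)=\min(|x|,m),\qquad\Sigma=\sum_{\alpha>0,\ s^\alpha=-1}\psi((\lambda,\alpha)).$$
The product in Lemma 4 is at most $e^{-\Sigma/(4m)}$. We claim that for some real $a$, with $a=0$ outside type A,
$$\sum_i\psi(\lambda_i-a)\le9\Sigma/m.\tag{1}$$

Outside type A, for each $(i,j)\in I\times I'$ the roots $e_i\pm e_j$ contribute at least $\frac12(\psi(\lambda_i)+\psi(\lambda_j))$ to $\Sigma$. This gives (1).

In type A we have $\Sigma=\sum_{I\times I'}\psi(\lambda_i-\lambda_j)$. Choose $a=\lambda_{j_0}$, with $j_0\in I'$, such that $\sum_{i\in I}\psi(\lambda_i-a)\le\Sigma/|I'|$. Now average the inequality $\psi(\lambda_j-a)\le\psi(\lambda_j-\lambda_i)+\psi(\lambda_i-a)$ over $i\in I$, and sum over $j\in I'$. This gives $\sum_{j\in I'}\psi(\lambda_j-a)\le2\Sigma/|I|$, and (1) follows.

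Let $y=\sum_i|\lambda_i-a|$ and $x=\min(\omega_\lambda,r)$. We have $\omega_\lambda\le(y^2+2my)/m$. So the left side of (1) is at least $\min(y,m)\ge x/3$. Lemma 4 now gives
$$\phi_\lambda\le e^{-x/108}+4e^{-m/18}.$$
Since $1/4\le x\le m$, this is at most $e^{-x/216}$ for large $m$. ∎

Let $\sigma$ be the law of $gtg^{-1}$, with $g\in S$ and $t\in T[4]$ uniform and independent. Convolution with $\sigma$ acts on the $\lambda$-isotypic part of $L^2(S)$ as the scalar $\phi_\lambda$.

**Lemma 6.** *There is an absolute integer $\ell$ such that the operator $P$ of convolution with $\sigma^{*\ell}$ has norm at most $1/4$ on mean-zero $L^2$ functions, and*
$$\|Pf\|_4^4\le\|f\|_2^4+8^{-r}\|f-\mathbb Ef\|_4^4$$
*for every bounded measurable $f$ with values in a separable real Hilbert space.*

*Proof.* The first assertion holds for large $\ell$ by Lemma 5 and (F5).

Write $P=\mathbb E+P_{\rm lo}+P_{\rm hi}$, according as $\omega_\lambda=0$, $0<\omega_\lambda\le r$, or $\omega_\lambda>r$. Factoring $P_{\rm lo}$ through $e^{4\Delta}$ gives, for large $\ell$,
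$$\|P_{\rm lo}\|_{2\to8}\le\sup_{\omega\ge1/4}e^{(4-c\ell)\omega}\le\tfrac14.$$
It follows that $\|P_{\rm hi}\|_{8\to8}\le3$. Also $\|P_{\rm hi}\|_{2\to2}\le e^{-c\ell r}$. By Riesz–Thorin, for large $\ell$,
$$\|P_{\rm hi}\|_{4\to4}\le3e^{-c\ell r/3}\le4^{-r}.$$
By the Marcinkiewicz–Zygmund theorem, these bounds hold with the same constants for Hilbert-valued functions.

Write $f=a+g$ with $a=\mathbb Ef$, and put $y=Pg$. Then
$$\mathbb Ey=0,\qquad\|y\|_2\le\tfrac14\|g\|_2,\qquad\|y\|_4\le\tfrac14\|g\|_2+4^{-r}\|g\|_4.$$
Pointwise, $|a+y|^4\le|a|^4+4|a|^2\langle a,y\rangle+8|a|^2|y|^2+3|y|^4$. Hence
$$\|Pf\|_4^4\le|a|^4+\tfrac12|a|^2\|g\|_2^2+\tfrac{24}{256}\|g\|_2^4+24\cdot256^{-r}\|g\|_4^4\le\|f\|_2^4+8^{-r}\|g\|_4^4.\qquad∎$$

Now let $S=S_1\times\dots\times S_p$ be a product of simply connected compact simple groups, of ranks $r_i$. Let $P_i$ and $\mathbb E_i$ act in the $i$-th variable, and put $P=\prod P_i$. For $J\subset\{1,\dots,p\}$ put
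$$r(J)=\sum_{i\in J}r_i,\qquad H_J=\prod_{i\notin J}S_i,\qquad\mathbb E_J=\prod_{i\in J}\mathbb E_i,\qquad L_J=\prod_{i\in J}(1-\mathbb E_i).$$
The next lemma is a rank-weighted form of the global hypercontractivity of Keevash, Lifshitz, Long and Minzer [KLLM].

**Lemma 7.** *For every compact $D\subset S$,*
$$\|P^21_D\|_4^4\le\mu(D)\max_J2^{-r(J)}\delta_{H_J}(D).$$

*Proof.* We first show, by induction on $p$, that bounded Hilbert-valued functions $h$ satisfy
$$\|Ph\|_4^4\le\sum_J8^{-r(J)}\,\mathbb E_J\big(\mathbb E_{J^c}|L_Jh|^2\big)^2.\tag{2}$$
Write $P=P_pP'$. Lemma 6 in the last variable gives
$$\|Ph\|_4^4\le\mathbb E\big(\mathbb E_p|P'h|^2\big)^2+8^{-r_p}\|P'L_{\{p\}}h\|_4^4.$$
In the first term, regard $h$ as a function of $p-1$ variables with values in a vector-valued $L^2(S_p)$. The inductive hypothesis then gives the terms of (2) with $p\notin J$. In the second term, apply the hypothesis with the last variable fixed. This gives the terms with $p\in J$.

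Take $h=P1_D$. The operator $L_JP$ is convolution with a signed measure of total variation at most $2^{|J|}$. By Minkowski's inequality, $\mathbb E_{J^c}|L_Jh|^2\le4^{|J|}\delta_{H_J}(D)$ everywhere. Since $|J|\le r(J)$, the right side of (2) is at most
$$\max_J2^{-r(J)}\delta_{H_J}(D)\cdot\sum_J\|L_JP1_D\|_2^2.$$
The last sum equals $\langle\prod_i(2-\mathbb E_i)P_i^2\,1_D,1_D\rangle$. This is at most $\mu(D)$, because each $(2-\mathbb E_i)P_i^2$ is an $L^2$-contraction by Lemma 6. ∎

**Proposition 8.** *Let $B$ be an $M$-approximate group in a compact connected semisimple Lie group $S$. There is a product $H$ of simple factors of $S$ with $\dim S/H=O(\log^2M)$ and $\mu_H(B^{16\ell+2})\ge M^{-64\ell}$.*

*Proof.* Pulling $B$ back to the universal cover, we may assume that $S$ is a product as above.

Let $T$ be any maximal torus, and put $B_T=B^2\cap T$. The fourth powers of the elements of $B_T$ form a subset of $B^8\cap T$, so this subset has measure at most $M^7\mu_T(B_T)$. Its preimage under the measure-preserving map $t\mapsto t^4$ is $B_TT[4]$. Hence $B_T$ has density at least $M^{-7}$ in some coset of $T[4]$, and therefore
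$$\mu_{T[4]}(B^4)\ge M^{-7}.$$

Averaging over $T$, the product measure $\sigma=\prod\sigma_i$ satisfies $\sigma(B^4)\ge M^{-7}$. With $D=B^{8\ell+1}$, we get $P^21_D\ge M^{-14\ell}$ on $B$. Thus
$$\|P^21_D\|_4^4\ge M^{-56\ell}\mu(B)\ge M^{-64\ell}\mu(D).$$

By Lemma 7, some $J$ satisfies $2^{-r(J)}\delta_{H_J}(D)\ge M^{-64\ell}$. Then $r(J)\le64\ell\log M$, and $\mu_{H_J}(D^2)\ge\delta_{H_J}(D)\ge M^{-64\ell}$. Finally $\dim S_i\le4r_i^2$, so $\dim S/H_J\le4r(J)^2$. ∎

## 5. Proof of Theorem B

If $K<2$, then (F2) gives $\mu(G)\le K\mu(A)$, and we take $H=G$. So let $K\ge2$.

By (F1) and outer regularity, there is a compact normal $H_0$ with Lie quotient and $\mu(A^2H_0)\le2\mu(A^2)$. The image of $A$ has doubling at most $2K$, and $\mu(AH_0)\le2K\mu(A)$. We may therefore assume that $G$ is a Lie group.

By Lemma 2(a) and (F7), $\dim G/N\le q(\lfloor\log K\rfloor)$. Take $\Lambda$ from (F3). Apply Proposition 3 to $\Lambda^2\cap T$, and Proposition 8 to $\Lambda^2\cap S_1\cdots S_p$. The resulting subgroups $H_1$ and $H_2$ are normal in $G$.

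Put $H=H_1H_2$. Then $\dim G/H=O(\log^2K)$. Since $\mu_H=\mu_{H_1}*\mu_{H_2}$, we have $\mu_H(\Lambda^j)\ge K^{-O(1)}$ for an absolute $j$. Lemma 1 gives $\mu(AH)\le K^{O(1)}\mu(A)$. ∎

## 6. Proof of Theorem A

Theorem B reduces the problem to bounded dimension, where we can argue with sequences.

**Lemma 9.** *Let $B_k$ be $M$-approximate groups in tori $T_k$, with $\mu(B_k)\to0$. For large $k$ there are subtori $T_k'$ of codimension one such that $\mu(B_kT_k')\to0$.*

*Proof.* We follow the rectification argument of Green and Ruzsa [GR], and drop the index $k$. Let $\nu$ be the uniform measure on $B^2$. Put $\beta=\mu(B^2)$, which tends to $0$, and $\gamma=\max_{\chi\ne1}|\hat\nu(\chi)|$.

By commutativity, $B^{2j}$ is covered by $(2j)^M$ translates of $B$. Cauchy–Schwarz and Parseval give
$$(2j)^{-M}\beta^{-1}\le\|\nu^{*j}\|_2^2\le1+\gamma^{2j-2}\beta^{-1}.$$
Letting $k\to\infty$ and then $j\to\infty$ shows that $\gamma\to1$. So there are a nontrivial character $\chi$ and a constant $z$ with $\int|\chi-z|\,d\nu\to0$.

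For $x\in B$, average $|\chi(x)-1|\le|\chi(xy)-z|+|\chi(y)-z|$ over $y\in B$. This gives $|\chi(x)-1|\le2M\int|\chi-z|\,d\nu$. Thus $\chi(B)$ lies in an arc of length $o(1)$. Take $T'$ to be the identity component of $\ker\chi$. ∎

In the next lemma, $U_\varepsilon$ is the closed $\varepsilon$-ball about $1$. Part (a) is due to Machado [M2], and part (c) adapts his double-counting argument from [M1].

**Lemma 10.** *Let $S$ be a compact simple Lie group with Lie algebra $\mathfrak s$. Let $\Gamma_k\subset S$ be $M$-approximate groups converging to a compact set $\Gamma$ in the Hausdorff metric. There is a subalgebra $\mathfrak m\subset\mathfrak s$, of codimension $b$ say, with the following properties. Write $D_\varepsilon=\exp\{Y\in\mathfrak m:|Y|\le\varepsilon\}$.*

(a) *For small $\varepsilon$, $\Gamma^2\cap U_\varepsilon=D_\varepsilon$. If $\Omega$ is covered by finitely many left translates of $\Gamma$, then $\Omega\cap U_\varepsilon\subset D_\varepsilon$ for small $\varepsilon$.*

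(b) *If $b=0$, there is $j$ such that $\Gamma_k^j=S$ for all large $k$.*

(c) *Let $\eta>0$ and let $k$ be large. Suppose that $X,Y$ are compact, $X$ is covered by $M$ left translates of $\Gamma_k$, and $Y$ is covered by $M$ right translates. Then*
$$\mu(XY)\ge(2^b-\eta)\min\{\mu(X),\mu(Y)\}.$$

*Proof.* (a) The set $\Gamma$ is symmetric and contains $1$. Each of its powers is covered by finitely many of its left translates. A left translate of $\Gamma$ either misses a neighbourhood of $1$, or contains $1$ and so lies in $\Gamma^2$. Thus $\Omega\subset\Gamma^2$ near $1$. Taking $\Omega=\Gamma^4$ shows that $\Gamma^2$ is a closed local subgroup. The local form of Cartan's closed subgroup theorem provides $\mathfrak m$.

(b) If $b=0$, then $\mu(\Gamma)>0$. Suppose that $\mu(\Gamma_k)\to0$ along a subsequence. By (F6)(1), $\Gamma_k$ lies within $o(1)$ of boundedly many cosets of a proper closed connected subgroup $H_k$.

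Along a further subsequence, either the $H_k$ are trivial, or their Lie algebras converge to a nonzero proper subalgebra $\mathfrak h$. In the second case, all limit points of the $H_k$ lie in the normalizer of $\mathfrak h$, which is a proper closed subgroup. In both cases $\mu(\Gamma)=0$, a contradiction. So $\mu(\Gamma_k)$ is bounded below, and (F2) proves (b).

(c) Suppose that $X_k,Y_k$ are counterexamples along a subsequence. We may assume that both $X_k$ and $Y_k^{-1}$ lie within $o(1)$ of $F\Gamma$, for a fixed finite set $F$.

Put $d=\dim S$ and $m=d-b$. Let $\tau$ be $m$-dimensional Hausdorff measure restricted to $Z=F\Gamma^3$, and let $v(\varepsilon)$ be the $m$-dimensional measure of $D_\varepsilon$. As $\varepsilon\to0$ we have, uniformly,
$$\tau(zU_\varepsilon)\ge v(\varepsilon)\quad(z\in F\Gamma),\qquad\tau(wU_{2\varepsilon})\le(2^m+o_\varepsilon(1))\,v(\varepsilon)\quad(w\in S).\tag{3}$$

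The first bound holds because $zD_\varepsilon\subset Z$. For the second, any two sufficiently close points $z,z'\in Z$ lie in intersecting sets $f\Gamma^3$ and $f'\Gamma^3$, so $z^{-1}z'\in\Gamma^{12}$. By (a), the set $Z\cap wU_{2\varepsilon}$ is contained in $zD_{4\varepsilon}$, for any of its points $z$. The exponential chart at $z$ is $(1+o_\varepsilon(1))$-bi-Lipschitz on $zU_{4\varepsilon}$. It maps this set into the intersection of $\mathfrak m$ with a ball of radius $(2+o_\varepsilon(1))\varepsilon$. This proves (3).

Fix a small $\varepsilon$. After replacing $(X_k,Y_k)$ by $(Y_k^{-1},X_k^{-1})$ if necessary, there is $y\in S$ with $\mu(Y_k\cap U_\varepsilon y)\ge\mu(X_k\cap xU_\varepsilon)$ for all $x$. By (F6)(2),
$$\mu(X_kY_k\cap xU_{2\varepsilon}y)\ge(2^d-o_\varepsilon(1))\,\mu(X_k\cap xU_\varepsilon).$$
Integrate with respect to $d\tau(x)$. Fubini's theorem and (3) give
$$(2^m+o_\varepsilon(1))\,v(\varepsilon)\,\mu(X_kY_k)\ge(2^d-o_\varepsilon(1))\,v(\varepsilon-o_k(1))\,\mu(X_k).$$
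For $\varepsilon$ small and then $k$ large, this is a contradiction. ∎

**Proposition 11.** *Let $n\ge0$ be an integer, $K<2^{n+1}$ and $d>q(n)$. There is $\delta=\delta(d,K)>0$ with the following property. If $G$ is a Lie group of dimension $d$ and $A\subset G$ has doubling at most $K$, then $\delta_H(A)\ge\delta$ for some nontrivial compact connected normal subgroup $H$.*

*Proof.* Suppose not, and take counterexamples $(G_k,A_k)$ for $\delta=1/k$. We drop the index $k$ and pass to subsequences freely. Take $\Lambda$ from (F3). By Lemma 1, for each fixed $j$ and each sequence of nontrivial compact connected normal subgroups $H$,
$$\mu_H(\Lambda^j)\to0.\tag{4}$$
Write $N=TS_1\cdots S_p$. We may assume that $a=\dim T$, the number $p$ and the isomorphism types of the $S_i$ are constant.

We quotient out $N$ in stages. At each stage we have a quotient $\bar G$, a compact subset $E$ of the image of $A$, and a compact normal subgroup $R$ of $\bar G$. Initially $E=A$. Let $\bar\Lambda$ be the image of $\Lambda$. Each set $x^{-1}E\cap R$ is covered by $M$ left translates of $\bar\Lambda^2\cap R$, and each set $Ey^{-1}\cap R$ by $M$ right translates. Lemma 2(a) supplies the next set $E$, in $\bar G/R$.

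*Step 1: the torus.* By (4) and Lemma 9, we can successively choose subtori $T=T_a\supset T_{a-1}\supset\dots\supset T_0=1$ such that the image of $\Lambda^2\cap T_i$ in the circle $T_i/T_{i-1}$ has measure $o(1)$.

Quotient out these circles in the order $i=1,\dots,a$. At each stage all fibres have measure $o(1)$, so (F2) allows $\kappa=2$. We obtain a set of doubling at most $2^{-a}K$ in $G/T$.

*Step 2: ordering the simple factors.* Write $S_I=\prod_{i\in I}S_i$. For $i\notin I$, say that $i$ is *full over $I$* if $S_i\subset\Lambda^jTS_I$ for some fixed $j$ and all large $k$. For each pair $(i,I)$, we may assume that the least admissible $j$ (possibly infinite) is either bounded or tends to infinity. The notion is then unaffected by passing to subsequences.

Suppose that $i$ is full over both $I$ and $I'$. Given $g,h\in S_i$, choose $u\in TS_I$ and $v\in TS_{I'}$ with $gu,hv\in\Lambda^j$. Then
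$$[gu,hv]=[g,h][u,v],\qquad[u,v]\in S_{I\cap I'}.$$
By Gotô's theorem every element of $S_i$ is a commutator. So $S_i\subset\Lambda^{4j}S_{I\cap I'}$. Hence $i$ is full over $I\cap I'$, and $I\cap I'\neq\emptyset$ by (4).

Call $i$ *linked* if it is full over some set. For each linked $i$, we can therefore choose an index $i^*\ne i$ that belongs to every set over which $i$ is full. After reversing the order of the factors if necessary,
$$\sum_{i\text{ linked}}\dim S_i\le2\sum_{i\text{ linked},\ i<i^*}\dim S_i.\tag{5}$$

*Step 3: the simple factors.* At stage $i$, let $\bar G=G/TS_1\cdots S_{i-1}$, and let $R$ be the image of $S_i$. We may identify $R$ with a fixed group and assume that $\Gamma_k=\bar\Lambda^2\cap R$ converges to a set $\Gamma$. Lemma 10 gives a subalgebra $\mathfrak m_i$ of codimension $b_i$, and allows $\kappa=2^{b_i}-o(1)$.

Suppose that $i$ is not linked, or that $i$ is linked with $i<i^*$. Then $i$ is not full over $\{1,\dots,i-1\}$, so $\mathfrak m_i$ is proper by Lemma 10(b). The algebra $\mathfrak m_i$ acts on $\mathfrak m_i^\perp$ by skew-symmetric maps. The kernel of this action is a proper ideal of the Lie algebra of $R$, so it is zero. Therefore
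$$\dim S_i\le b_i+b_i(b_i-1)/2=q(b_i).$$

If $i$ is linked with $i<i^*$, more is true. The group $TS_I$ centralizes $S_i$ whenever $i\notin I$. So every inner automorphism of $R$ is conjugation by an element of $\bar\Lambda^j$, with $j$ fixed. Hence, for $u\in R$, the set $u\Gamma_k^2u^{-1}\subset\bar\Lambda^{2j+4}\cap R$ is covered by boundedly many left translates of $\Gamma_k$.

In the limit, $u\Gamma^2u^{-1}$ is covered by finitely many left translates of $\Gamma$. By Lemma 10(a), $\operatorname{Ad}(u)\mathfrak m_i\subset\mathfrak m_i$. Thus $\mathfrak m_i$ is a proper ideal, so it is zero. Then $b_i=\dim S_i\ge3$, which gives $2\dim S_i\le q(b_i)$.

Together with (5), these bounds give $\sum_i\dim S_i\le\sum_iq(b_i)$.

*Step 4: conclusion.* Put $m=n-a-\sum b_i$. We have found a subset of $G/N$ of doubling at most $(1+o(1))K2^{-a-\sum b_i}$. For large $k$ this is less than $2^{m+1}$. By (F7) and the superadditivity of $q$,
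$$d\le a+\sum_iq(b_i)+q(m)\le q(n),$$
a contradiction. ∎

**Proof of Theorem A.** Put $n=\lfloor\log K\rfloor$ and $K'=(K+2^{n+1})/2$, so that $K'>K$ and $\lfloor\log K'\rfloor=n$. By Lemma 1, it suffices to find $H$ with Lie quotient of dimension at most $q(n)$ and with $\delta_H(A)$ bounded below in terms of $K$.

We use the following reduction. Suppose that $\delta_{H_1}(A)\ge\delta$. Lemma 2(b) gives a set $E_t\subset G/H_1$ of doubling at most $K'$, with $t\ge\delta(1/K-1/K')$. For each compact normal $H\supset H_1$, integration over $H/H_1$ gives
$$\delta_H(A)\ge t\,\delta_{H/H_1}(E_t).$$
So it is enough to solve the problem for $E_t$ in $G/H_1$.

First let $G$ be a Lie group of dimension $d$. We obtain a lower bound depending only on $d$ and $K$ by induction on $d$, for all $K$ simultaneously. If $d\le q(n)$, take $H=1$. Otherwise take $H_1$ from Proposition 11. The reduction then lowers the dimension.

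For general $G$, Theorem B gives $H_1$ with $\delta_{H_1}(A)\ge K^{-C}$ and with Lie quotient of dimension at most $C(\log K)^2$. Apply the reduction once more, and then the Lie case. ∎

## 7. Sharpness

**The dimension.** As observed in [AJTZ], for $n\ge2$ the group $\mathrm{SO}^+(n,1)$ contains sets of doubling arbitrarily close to $2^n$. It has dimension $q(n)$ and no nontrivial compact normal subgroup. So the dimension bound is sharp in Theorem A, and sharp up to $C$ in Theorem B.

**The density.** Let $A$ be any compact set of measure $1/K$ in $\mathrm{SO}(2m+1)$, with $m$ large in terms of $K$. The dimension bound forces $H=G$. Hence $\mu(AH)/\mu(A)=K$, and a power of $K$ is necessary in Theorem B.

**The theorems cannot be merged.** Let $m\ge2$ be even and $G=\mathrm{SO}(m+1)$. Let $A_\theta$ consist of the rotations that move a fixed unit vector through an angle at most $\theta<\pi/2$. Then $A_\theta^2\subset A_{2\theta}$, and $\mu(A_\theta)$ is proportional to $\int_0^\theta\sin^{m-1}u\,du$.

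Since $\sin2u<2\sin u$, the doubling $K$ of $A_\theta$ is less than $2^m$. Thus $\dim G=q(m)>q(\lfloor\log K\rfloor)$, and Theorem A forces $H=G$. But $1/\mu(A_\theta)\to\infty$ as $\theta\to0$. So $C(K)$ is necessarily unbounded on $[1,2^m)$, and in particular cannot be polynomial.

**Proposition D.** *There are $c>0$ and arbitrarily large $K$ with the following property. Some $G$ contains a set $A$ of doubling at most $K$ whose image has doubling at least $cK^3$ in every quotient allowed by Theorem A or Theorem B.*

*Proof.* Let $L=\mathbb C\rtimes(\mathbb R/2\pi\mathbb Z)$, with product $(z,\theta)(z',\theta')=(z+e^{i\theta}z',\theta+\theta')$ and Haar measure $dz\,d\theta$. For a large integer $m$, put $\varepsilon=m^{-2}$ and
$$R=[0,1]+i[0,1/m],\qquad Q=\{1,\dots,m\}+i[0,1],$$
$$Y=R\times(\tfrac\pi2+[0,\varepsilon]),\qquad Z=Q\times(-\tfrac\pi2+[0,\varepsilon]).$$
Then $\mu(Y)=\varepsilon/m$ and $\mu(Z)=0$.

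Consider the first coordinates of the products. Those of $Y^2$ are bounded. Those of $YZ$ lie within $O(1/m)$ of $m$ horizontal segments of length $2$. Those of $ZY$ lie within $O(1/m)$ of $m$ vertical segments of length $2$. Hence
$$\mu(Y^2\cup YZ\cup ZY)=O(\varepsilon).$$
On the other hand, $Z^2$ contains $(Q-iQ)\times(-\pi+[0,\varepsilon])$, and $Q-iQ$ is a square of side $m$. So $\mu(Z^2)\ge m^2\varepsilon$.

Let $S=\mathrm{SO}(2j+1)$ with $j$ large in terms of $m$. Put
$$G=L\times S,\qquad A=(Y\times S)\cup(Z\times\{1\}).$$
The set $Z^2\times\{1\}$ is null, so $A$ has doubling at most $K=C_0m$, for an absolute constant $C_0$. The only compact normal subgroups of $G$ are $1$ and $S$, so the dimension bound forces $H=S$. The image of $A$ is then $Y\cup Z$, which has doubling at least $m^3$. ∎
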